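# The Lifshitz law for two-dimensional integer-valued interfaces at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat-bath dynamics of the two-dimensional Discrete Gaussian model at high temperature has relaxation time of order $L^2$ in a box of side $L$. It mixes in time $O(L^2\log L)$ from every configuration of polynomial height, and this order is attained. The relaxation estimate and the mixing upper bound hold for all nearest-neighbour height models with second differences between two positive constants. We also prove two-sided free-field bounds on the covariance for arbitrary domains and boundary conditions. The proof is a non-perturbative version of the position-space flow method of Borji and Kopper.

## 1. Introduction

### 1.1 Results

Let $\Lambda\subset\mathbb Z^2$ be finite and nonempty, with outer vertex boundary $\partial\Lambda$, and put $\bar\Lambda=\Lambda\cup\partial\Lambda$. Orient the edges that meet $\Lambda$. Each such edge carries a potential $U_e:\mathbb Z\to\mathbb R$ with
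$$1\le U_e''(n):=U_e(n+1)-2U_e(n)+U_e(n-1)\le K. \tag{1}$$
Extend $\sigma\in\mathbb Z^\Lambda$ by boundary values $\tau\in\mathbb Z^{\partial\Lambda}$, and set
$$H(\sigma,\tau)=\frac1T\sum_eU_e(\nabla_e\sigma),\qquad \mu(\sigma)\propto e^{-H(\sigma,\tau)}. \tag{2}$$
The Discrete Gaussian model is the case $U_e(n)=n^2/2$. In general the potentials need not be even or equal to one another.

Let $A=-\Delta_\Lambda$ be the Dirichlet Laplacian, so that $(f,Af)=\sum_e(\nabla_ef)^2$ for $f$ extended by zero. Let $\lambda$ be its smallest eigenvalue. Write $E_x$, $\operatorname{Var}_x$ and $\operatorname{Ent}_x$ for expectation, variance and entropy conditional on all heights other than $\sigma_x$. Here $\operatorname{Ent}F=E(F\log F)-EF\log EF$. The heat-bath dynamics $(\sigma_t)$ has generator $\mathcal G=\sum_{x\in\Lambda}(E_x-1)$.

**Theorem 1.** There are $T_0,c,C>0$, depending only on $K$, such that the following hold for all $T\ge T_0$, all $\Lambda$ and $\tau$, and all potentials satisfying (1).

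(a) For bounded $F\ge0$, $\ c\lambda\operatorname{Ent}_\mu F\le\sum_x\mu(\operatorname{Ent}_xF)$.

(b) The spectral gap of $\mathcal G$ lies between $c\lambda$ and $C\lambda$.

(c) For every initial state $\sigma$,
$$\|\mathbb P_\sigma(\sigma_t\in\cdot)-\mu\|_{\rm TV}^2\le\tfrac12e^{-c\lambda t}\log(1/\mu(\sigma)).$$

**Corollary 2.** Fix a potential $U_e=U$ satisfying (1), $T\ge T_0$ and $k\ge1$. On $\Lambda=\{1,\dots,L\}^2$ the relaxation time is of order $L^2$. The total variation distance at time $CkL^2\log L$ tends to $0$ as $L\to\infty$, uniformly over initial and boundary heights bounded by $L^k$.

For the Discrete Gaussian model with $\tau=0$, there are initial states bounded by $L^3$ for which the distance at time $cL^2\log L$ tends to $1$.

**Theorem 3.** Under the hypotheses of Theorem 1,
$$\frac T{4K}A^{-1}\le\operatorname{Cov}_\mu(\sigma)\le2TA^{-1},$$
and for all $f\in\mathbb R^\Lambda$,
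$$\frac T{8K}(f,A^{-1}f)\le\log\mu\big(e^{(f,\sigma-\mu\sigma)}\big)\le T(f,A^{-1}f).$$

In particular, the height at the centre of a box has variance of order $T\log L$ for every boundary condition. Our results do not reach the roughening temperature, and (1) excludes the solid-on-solid potential $|n|$.

### 1.2 Previous results

The Lifshitz law predicts relaxation time $L^2$ and mixing time $L^2\log L$ for reversible dynamics of rough interfaces. See [1, §1.3] for a recent account. Sharp results are known for one-dimensional interfaces and for the real-valued Gaussian free field [12].

For discrete two-dimensional interfaces, the strongest results concern lozenge tilings, whose equilibrium is exactly solvable. Their mixing time is of order $L^2\log L$ for a nonlocal dynamics [20], and is $L^{2+o(1)}$ for single flips in special domains [8, 1].

For the Discrete Gaussian model at high temperature, Bauerschmidt and Bodineau [2] proved a gap of order $L^{-2}$ when the Laplacian is replaced by its *hierarchical* version. They identified convexity of the renormalised Hamiltonian at large fields as the main obstacle to going further. Proposition 6 below proves this convexity on $\mathbb Z^2$. I know of no earlier polynomial upper bound on the relaxation time of the nearest-neighbour model in its rough phase.

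Field-uniform Hessian bounds are known for the ultraviolet problem of the massive sine-Gordon model, for $\beta<6\pi$ [3] and recently for $\beta<8\pi$ [18]. There the couplings are summable over scales. In our problem the gradient part of the Hessian does not decay with the scale.

In equilibrium, delocalisation is due to Fröhlich and Spencer [11]. The scaling limit of the Discrete Gaussian model at high temperature was obtained in [4], and the preprint [16] announces it throughout the rough phase. With arbitrary boundary data, *lower* bounds on the variance are known for the Discrete Gaussian model [13], and for $|n|^p$ with $0<p\le2$ and related potentials having a suitable analytic interpolation [17]. The upper bounds I know of, such as [19], use duality or correlation inequalities at zero tilt. Theorem 3 gives both bounds assuming only (1).

### 1.3 Method

Borji and Kopper [5], building on [15], control a renormalisation flow without translation invariance. They fix one argument of each kernel as a root and fold the others with test functions whose class is preserved by the flow. Their bounds carry weights that decay away from the root at the current scale. The relevant part of a kernel is a position-dependent coupling, found by testing against the constant function. The rest is estimated by telescoping differences of the test function.

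We apply this scheme to the exact effective potential, uniformly in the background field. Tent functions replace their heat kernels, and the relevant coupling is the row sum of the Hessian. Two further arguments replace their induction on the loop order:

- Periodicity in the height shows that the row sums decay like a large power of the scale (Lemma 9).
- A variational inequality controls the rest of the Hessian with a summable loss over the scales (§4.5).

Two devices in Lemmas 8 and 9 also appear in Radu's work [18]. One is to project local terms onto zero average under global shifts. The other is to differentiate the Gaussian density rather than the observable.

**Conventions.** We choose three parameters in order. First, $R$ is large depending on $K$. Next, $\eta\le e^{-R}$ is small depending on $K,R$. Finally, $T\ge\eta^{-5}$ is large depending on $K,R,\eta$. We put
$$\gamma=\eta T.$$
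In §§2–4, $C$ depends only on $K$, and $C_R$ only on $K,R$.

For lattice points, $|x|$ is the sup norm and $d(x)$ is the corresponding distance to $\mathbb Z^2\setminus\Lambda$. We write $\|\cdot\|$ for Euclidean and operator norms, $\delta_x$ for a coordinate vector, and $\mathbf 1$ for the all-ones vector. Matrix inequalities are inequalities of quadratic forms.

## 2. Test functions

Put $\ell_j=2^j$. For $b\in\ell_j\mathbb Z^2$ let
$$u_{j,b}(x)=\prod_{i=1,2}\big(1-|x_i-b_i|/\ell_j\big)_+ .$$
For each $j$ these functions sum to $1$. Define
$$B_j=\{b\in\ell_j\mathbb Z^2:d(b)\ge\ell_j\},\qquad S_j\xi=\sum_{b\in B_j}\xi_bu_{j,b}.$$
The tents indexed by $B_j$ are supported in $\Lambda$, and they sum to $1$ wherever $d\ge2\ell_j$. Note that $S_0=I$. For $a\in B_{j+1}$,
$$u_{j+1,a}=\sum_{b\in B_j,\ |b-a|\le\ell_j}u_{j+1,a}(b)\,u_{j,b}. \tag{3}$$
The coefficients sum to $4$ over $b$, and to at most $1$ over $a$.

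**Lemma 4.**

(i) $\|S_j\|\le\ell_j$, $\ (u_{j,b},Au_{j,b})\le C$ for $b\in B_j$, and $\sum_jS_jS_j^{\mathsf T}\le CA^{-1}$.

(ii) For $r\ge1$, $\ \sum_{x\in\Lambda}e^{-d(x)/r}f(x)^2\le Cr^3(f,Af)$.

(iii) If $Z$ is a symmetric matrix on $\Lambda$ with $|Z(x,y)|\le ae^{-|x-y|/r}$ and $r\ge1$, then
$$\pm\big(Z-\operatorname{diag}(Z\mathbf 1)\big)\le Car^4A.$$

*Proof.* (i) The first bound is Schur's test and the second is immediate. The third is the upper bound for the multilevel preconditioner of [6], and we recall its proof.

Let $f_j=S_j\xi_j$. By Jensen's inequality, $\sum_{x:x_1\in\ell_j\mathbb Z}f_j(x)^2\le\ell_j\|\xi_j\|^2$. The horizontal second difference of $f_j$ is supported on these lines. There it equals $\ell_j^{-1}$ times the second difference with step $\ell_j$, so its norm is at most $4\ell_j^{-1/2}\|\xi_j\|$. The vertical direction is the same. Hence for $i\le j$,
$$|(f_i,Af_j)|\le8\cdot2^{-(j-i)/2}\|\xi_i\|\|\xi_j\|.$$
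Thus $(\xi_j)_j\mapsto A^{1/2}\sum_jS_j\xi_j$ has norm at most $C$. So does its transpose, which is the claim.

(ii) A point with $d(x)\le r$ is joined to $\Lambda^c$ by a path of at most $2r$ edges. Each edge lies on at most $Cr^2$ such paths, one being chosen for each point. Cauchy–Schwarz gives $\sum_{d(x)\le r}f(x)^2\le Cr^3(f,Af)$. Apply this with $r,2r,3r,\dots$ and sum.

(iii) The quadratic form equals $-\frac12\sum_{x,y}Z(x,y)(f(x)-f(y))^2$. Telescoping gives $\sum_x(f(x+z)-f(x))^2\le4|z|^2(f,Af)$. Now sum over $z$. ∎

## 3. Measures with a large mass

We begin with a one-dimensional fact. Suppose $\psi:\mathbb Z\to\mathbb R$ has second differences in $[1/v,\kappa/v]$, where $v\ge1$. Let $n_0$ minimise $\psi$, and let $\rho\propto e^{-\psi}$. Summing second differences shows that $\psi(n_0+k)-\psi(n_0)$ lies between $|k|(|k|-1)/(2v)$ and $\kappa|k|(|k|+1)/(2v)$. It also gives
$$\rho(n_0+k)\le C_\kappa v^{-1/2}e^{-k^2/(4v)},\qquad|\psi(n_0+k+1)-\psi(n_0+k)|\le\kappa(|k|+1)/v. \tag{4}$$
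In particular, $\rho$ has variance at most $C_\kappa v$.

In this section
$$\pi\propto e^{-\Psi},\qquad\Psi(\sigma)=H(\sigma,\tau)+\|\sigma-y\|^2/(2\gamma), \tag{5}$$
where $y\in\mathbb R^\Lambda$ is arbitrary. Conditional expectations refer to $\pi$. Its one-site conditional laws satisfy (4) with $v=\gamma$ and $\kappa=2$. Write
$$D_x^\pm F(\sigma)=\pm\big(F(\sigma\pm\delta_x)-F(\sigma)\big),\qquad\operatorname{Lip}_xF=\sup|D^+_xF|.$$

**Lemma 5.** For bounded $F\ge0$ and for $G\in L^2(\pi)$,
$$\operatorname{Ent}_\pi F\le2\sum_x\pi(\operatorname{Ent}_xF),\qquad\operatorname{Var}_\pi G\le2\sum_x\pi(\operatorname{Var}_xG). \tag{6}$$
For Lipschitz $F,G$,
$$|\operatorname{Cov}_\pi(F,G)|\le C\gamma\sum_{x,z}(C\eta)^{|x-z|_1}\operatorname{Lip}_xF\operatorname{Lip}_zG. \tag{7}$$

*Proof.* We first show that, with $\alpha=C\eta$ and $z\ne x$,
$$\operatorname{Lip}_z(\log E_xe^f)\le\operatorname{Lip}_zf+\alpha1_{x\sim z}\operatorname{Lip}_xf. \tag{8}$$
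Let $\rho$ be the conditional law at $x$, and write $\rho_h\propto e^h\rho$. Raising $\sigma_z$ by one changes $f$ by at most $\operatorname{Lip}_zf$. It changes $\rho$ to $\rho_k$, where $k$ has increments in $[0,K/T]$ and is constant unless $x\sim z$.

View $f$ as a function of $n=\sigma_x$, and let $a=\operatorname{Lip}_xf$. Then
$$\log\rho_k(e^f)-\log\rho(e^f)=\int_0^1\big[\rho_{sk+f}(k)-\rho_{sk}(k)\big]\,ds.$$
The functions $k$ and $an\pm f$ are nondecreasing, so
$$\rho_{sk-an}(k)\le\rho_{sk+f}(k)\le\rho_{sk+an}(k).$$
Every $\rho_{sk+tn}$ with $0\le s\le1$ satisfies (4). Therefore $\frac d{dt}\rho_{sk+tn}(k)=\operatorname{Cov}(k,n)$ lies in $[0,C\gamma/T]$. This proves (8). We may assume $4\alpha\le e^{-2}$.

For (6) we adapt the Lipschitz contraction argument of Caputo, Münch and Salez [9]. Put $m=|\Lambda|-\frac12$. For a probability density $F$ with $\log F$ Lipschitz, define
$$J(F)=\sum_x\operatorname{Ent}_\pi(E_xF)-m\operatorname{Ent}_\pi F,\qquad F^+\propto\exp\Big(\frac1m\sum_x\log E_xF\Big).$$
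The first inequality in (6) says that $J(F)\le0$. By the Gibbs variational principle, the density $F^+$ maximises
$$G\mapsto\sum_x\pi(G\log E_xF)-m\operatorname{Ent}_\pi G$$
among densities. This functional equals $J(F)$ at $G=F$. It is always at most $J(G)$, by positivity of relative entropy. Thus $J(F)\le J(F^+)$.

By (8), passing from $F$ to $F^+$ multiplies $\max_z\operatorname{Lip}_z\log F$ by at most $(|\Lambda|-1+4\alpha)/m<1$. Since $\pi$ has Gaussian tails, the entropies of the iterates tend to zero. As $J\le\frac12\operatorname{Ent}_\pi$, we get $J(F)\le0$. Approximation covers all bounded $F\ge0$. Linearisation and density give the variance inequality.

For (7), apply (8) to $\varepsilon F$ and let $\varepsilon\to0$. This gives (8) with $E_xF$ and $F$ in place of $\log E_xe^f$ and $f$. Let $\mathsf a$ be the adjacency matrix of $\Lambda$. Expanding in powers of $\sum_xE_x$ gives the componentwise bound
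$$\operatorname{Lip}(e^{t\mathcal G}F)\le e^{-t(I-\alpha\mathsf a)}\operatorname{Lip}F.$$
Insert it into
$$\operatorname{Cov}_\pi(F,G)=\int_0^\infty\sum_x\pi\big(\operatorname{Cov}_x(e^{t\mathcal G}F,G)\big)\,dt.$$
Then (7) follows from (4) and $(I-\alpha\mathsf a)^{-1}(x,z)\le2(4\alpha)^{|x-z|_1}$. ∎

## 4. The flow

### 4.1 Definition and main estimate

To retain periodicity in the height, we treat the boundary values as variables. Fix a smooth $\chi\ge0$ supported in $(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(s-k)=1$. For real $\tau$, extend (2) by
$$H(\sigma,\tau)=\sum_{k\in\mathbb Z^{\partial\Lambda}}H(\sigma,k)\prod_{z\in\partial\Lambda}\chi(\tau_z-k_z).$$
For each $\tau$ this is again a Hamiltonian of the form (1)–(2). The derivative $\partial H/\partial\tau_z$ depends only on the heights adjacent to $z$. It is $C/T$-Lipschitz in each of them, because $\sum_k\chi'(s-k)=0$.

For $\varphi\in\mathbb R^{\bar\Lambda}$ define
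$$V_0(\varphi)=-\log\sum_{\sigma\in\mathbb Z^\Lambda}e^{-H(\sigma,\varphi_{\partial\Lambda})-\|\sigma-\varphi_\Lambda\|^2/(2\gamma)},\qquad V_{j+1}(\varphi)=-\log\mathbb E\,e^{-V_j(\varphi+\sqrt\gamma S_j\xi)},$$
where $\xi$ is standard Gaussian in $\mathbb R^{B_j}$. If $\varphi_{\partial\Lambda}=\tau$ is integer, then $e^{-V_j}$ is proportional to the density of $\sigma+\zeta$. Here $\sigma\sim\mu$, and $\zeta$ is an independent centred Gaussian vector with covariance
$$\Gamma_j=\gamma\Big(I+\sum_{i<j}S_iS_i^{\mathsf T}\Big).$$

Call $F(\varphi)$ an *observable* if it is smooth, it and its derivatives have polynomial growth, and $F(\varphi+\mathbf 1)=F(\varphi)$. Each $V_j$ is an observable. The operations below preserve this class, and differentiation under the integrals is legitimate. We write $\partial_f$ for the derivative in direction $f$, $\partial_x=\partial_{\delta_x}$, and $\|F\|_\infty=\sup_\varphi|F(\varphi)|$.

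Set
$$r_j=R^24^j,\qquad\Omega_j=\{y\in\Lambda:d(y)\ge r_j\},\qquad\theta_j=e^{-R(j+1)/20}.$$
Define the Hessian, its row sums and a splitting of it by
$$X_j=(\partial_x\partial_yV_j)_{x,y\in\Lambda},\qquad m_j=X_j\mathbf 1,\qquad M_j=\operatorname{diag}(m_j1_{\Omega_j}),\qquad N_j=X_j-M_j.$$

**Proposition 6.** For all $j\ge0$ and all $\varphi$,
$$\frac1{2T}A\le N_j\le\frac{2K}TA,\qquad\|M_j\|\le\frac{\theta_j}T.$$

In the proof, $p_j$ stands for $R^{C(j+1)}$, where $C$ depends only on $K$ and may change between occurrences. Thus $p_j$ absorbs fixed powers of $\ell_j$ and $r_j$.

### 4.2 The initial potential

**Lemma 7.** For each $\varphi$ there is a weighted Dirichlet Laplacian $A_\varphi$, with conductances in $[1/T,K/T]$, such that
$$|X_0(x,y)-A_\varphi(x,y)|\le C\eta T^{-1}e^{-2|x-y|}. \tag{9}$$
Moreover, for $x\in\Lambda$,
$$\|\partial_x\partial_yV_0\|_\infty\le CT^{-1}e^{-2|x-y|}\quad(y\in\bar\Lambda),\qquad\|\partial_x\partial_y^2V_0\|_\infty\le CT^{-1}\quad(y\in\Lambda). \tag{10}$$

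*Proof.* Let $\pi\propto e^{-\Psi}$ be the measure (5) that occurs in $V_0(\varphi)$. Then
$$X_0(x,y)=\gamma^{-1}1_{x=y}-\gamma^{-2}\operatorname{Cov}_\pi(\sigma_x,\sigma_y).$$
Give the edge $e$ the conductance $T^{-1}\pi(U_e''(\nabla_e\sigma))$. For $|x-y|_1\ge2$, (9) follows from (7).

For the remaining entries, put
$$k_x=D_x^+H,\qquad a_x=D_x^+\Psi=k_x+(\sigma_x-\varphi_x+\tfrac12)/\gamma.$$
Shifting the summation variable gives $\pi(F(1-e^{-a_x}))=\pi(D_x^-F)$. By (4), the $L^2(\pi)$ norms of $1-e^{-a_x}$ and $a_x-1+e^{-a_x}$ are at most $C\gamma^{-1/2}$ and $C\gamma^{-1}$ respectively. Hence
$$\operatorname{Cov}_\pi(F,a_x)=\pi(D_x^-F)+O\big(\gamma^{-1}\sqrt{\operatorname{Var}_\pi F}\big),\qquad|\pi(D_x^\pm F)|\le C\gamma^{-1/2}\sup|F|. \tag{11}$$
By (7), $\operatorname{Var}\sigma_x\le C\gamma$ and $\operatorname{Var}k_x\le C\gamma/T^2$. Therefore
$$\begin{aligned}\gamma^{-2}\operatorname{Cov}(\sigma_x,\sigma_y)&=\gamma^{-1}\operatorname{Cov}(\sigma_x,a_y)-\operatorname{Cov}(a_x,k_y)+\operatorname{Cov}(k_x,k_y)\\&=\gamma^{-1}1_{x=y}-\pi(D_x^-D_y^+H)+O(\gamma^{-3/2}+\eta/T).\end{aligned}$$
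For $x=y$ we have $\pi(D_x^-D_x^+H)=A_\varphi(x,x)$. For an edge $e=\{x,y\}$ we have
$$D_x^-D_y^+H(\sigma)=-T^{-1}U_e''(\nabla_e(\sigma+\delta_y)).$$
By (11), its mean is $A_\varphi(x,y)+O(\gamma^{-1/2}/T)$. Since $\gamma^{-1/2}/T\le\gamma^{-3/2}\le\eta/T$, this proves (9).

The first bound in (10) follows from (9) when $y\in\Lambda$. For $y\in\partial\Lambda$, apply (7) to $\partial_x\partial_yV_0=\gamma^{-1}\operatorname{Cov}(\sigma_x,\partial H/\partial\tau_y)$.

Finally, put $Y=\sigma_y-\pi\sigma_y$, so that $\partial_x\partial_y^2V_0=-\gamma^{-3}\operatorname{Cov}(\sigma_x,Y^2)$. By (6) and (4),
$$\operatorname{Var}(Y^2)\le2\pi(\operatorname{Var}_yY^2)\le C\gamma(\pi Y^2+\gamma)\le C\gamma^2.$$
The third derivative is thus at most $C\gamma^{-3/2}\le C/T$ in absolute value. ∎

### 4.3 One step

Define the rooted seminorm and the strength of the interaction at scale $j$ by
$$[F]_{j,x}=\sum_{b\in B_j}e^{|b-x|/\ell_j}\|\partial_{u_{j,b}}F\|_\infty,\qquad s_j=\max_{b\in B_j}[\partial_{u_{j,b}}V_j]_{j,b}.$$
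Empty sums and maxima are zero. By (3),
$$[F]_{j+1,x}\le2\sum_{b\in B_j}e^{|b-x|/(2\ell_j)}\|\partial_{u_{j,b}}F\|_\infty\le2[F]_{j,x}. \tag{12}$$
Splitting the middle sum at distance $R\ell_j$ gives
$$[F]_{j+1,x}\le2e^{-R/2}[F]_{j,x}+C_R\max_{b\in B_j}\|\partial_{u_{j,b}}F\|_\infty. \tag{13}$$

For fixed $\varphi$, let $\langle\cdot\rangle$ and $\operatorname{Cov}$ refer to the probability density on $\mathbb R^{B_j}$ proportional to $e^{-\Phi}$, where
$$\Phi(\xi)=\tfrac12\|\xi\|^2+V_j(\varphi+\sqrt\gamma S_j\xi).$$
Observables inside these averages are evaluated at $\varphi+\sqrt\gamma S_j\xi$. Put $P_jF(\varphi)=\langle F\rangle$. Then
$$\partial_fV_{j+1}=P_j\partial_fV_j,\qquad\partial_fP_jF=P_j\partial_fF-\operatorname{Cov}(F,\partial_fV_j). \tag{14}$$
Let $\Pi F(\varphi)=\int_0^1F(\varphi+s\mathbf 1)\,ds$. This projection commutes with derivatives and increases none of our norms.

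**Lemma 8.** Suppose $\gamma s_j\le\frac12$. For observables with finite norms on the right,
$$|\operatorname{Cov}(F,G)|\le2\gamma e^{-|x-y|/\ell_j}[F]_{j,x}[G]_{j,y},\qquad[P_jF]_{j,x}\le2[F]_{j,x}. \tag{15}$$
If also $\Pi F=0$, then
$$\|P_jF\|_\infty+[P_jF]_{j+1,x}\le5e^{-R/2}\big(\|F\|_\infty+[F]_{j,x}\big)+\sum_{y\in\bar\Lambda:\ d(y)<2\ell_j}\|\partial_yF\|_\infty. \tag{16}$$

*Proof.* We drop the index $j$ where possible. Let $h(b,b')=\|(u_b,Xu_{b'})\|_\infty$. The rows of $\gamma h$, weighted by $e^{|b-b'|/\ell}$, have sums at most $\frac12$. In particular, $\operatorname{Hess}\Phi=I+\gamma S^{\mathsf T}XS$ lies between $\frac12I$ and $\frac32I$.

For such a density and functions with bounded gradients, the Helffer–Sjöstrand formula [14] states that
$$\operatorname{Cov}(F,G)=\langle\nabla_\xi F\cdot\mathcal A^{-1}\nabla_\xi G\rangle,\qquad\mathcal A=\mathcal L+I+\gamma S^{\mathsf T}XS. \tag{17}$$
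Here $\mathcal L=-\Delta_\xi+\nabla\Phi\cdot\nabla_\xi$ is nonnegative and self-adjoint in $L^2(e^{-\Phi})$, and acts componentwise.

Expand $\mathcal A^{-1}$ around $(\mathcal L+I)^{-1}$. Its $(b,b')$ entry has operator norm at most $Q(b,b')$, where
$$Q=\sum_{k\ge0}(\gamma h)^k,\qquad\sum_{b'}e^{|b-b'|/\ell}Q(b,b')\le2. \tag{18}$$
Thus
$$|\operatorname{Cov}(F,G)|\le\gamma\sum_{b,b'}\|\partial_{u_b}F\|_\infty\,Q(b,b')\,\|\partial_{u_{b'}}G\|_\infty.$$
This gives the first bound in (15). Together with (14), it also gives $[PF]_{j,x}\le(1+2\gamma s_j)[F]_{j,x}$.

Translating $\xi$ shows that $\partial_{u_b}PF=\gamma^{-1/2}\operatorname{Cov}(F,\xi_b)$. By (17), $\operatorname{Var}\xi_b\le2$. Hence (13) and (15) give
$$[PF]_{j+1,x}\le4e^{-R/2}[F]_{j,x}+C_R\gamma^{-1/2}\|F\|_\infty. \tag{19}$$

Now suppose $\Pi F=0$. Then $F=\partial_{\mathbf 1}\tilde F$, where $\tilde F(\varphi)=\int_0^1sF(\varphi+s\mathbf 1)\,ds$. Each norm of $\tilde F$ is at most the same norm of $F$. On $\bar\Lambda$ write
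$$\mathbf 1=Sa+\sum_{b\in B_j:\ |b-x|>R\ell}u_b+\omega,\qquad a_b=1_{|b-x|\le R\ell}.$$
Here $0\le\omega\le1$, and $\omega$ is supported on $\{d<2\ell\}$. Integration by parts gives
$$P\partial_{Sa}\tilde F=\gamma^{-1/2}\langle\tilde F\,a\cdot\nabla\Phi\rangle,\qquad\langle(a\cdot\nabla\Phi)^2\rangle=\langle(a,\operatorname{Hess}\Phi\,a)\rangle\le C_R.$$
Consequently,
$$\|PF\|_\infty\le C_R\gamma^{-1/2}\|F\|_\infty+e^{-R}[F]_{j,x}+\sum_{d(y)<2\ell}\|\partial_yF\|_\infty.$$
Add (19) and take $\gamma$ large. ∎

### 4.4 The relevant coupling

**Lemma 9.** Suppose $\gamma s_i\le\frac12$ for all $i<j$. Then for all $\varphi$,
$$|X_j(x,y)|\le p_jT^{-1}e^{-|x-y|/\ell_j},\qquad\|M_j\|\le\theta_j/T.$$

*Proof.* For $j=0$ this follows from Lemma 7, since $A_\varphi\mathbf 1=0$ on $\Omega_0$. Let $j\ge1$.

*Step 1: decomposition of the row sums.* For $x\in\bar\Lambda$ define
$$g_i^x=\partial_xV_i,\qquad w_0^x=(1-\Pi)g_0^x,\qquad w_{i+1}^x=(1-\Pi)P_iw_i^x.$$
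Let $W_i=\partial_{\mathbf 1}V_i=\sum_xg_i^x$. Periodicity of $V_i$ gives $\Pi W_i=0$. By (14), $W_{i+1}=P_iW_i=(1-\Pi)P_iW_i$. Induction gives $W_i=\sum_xw_i^x$. Differentiating at $y\in\Lambda$, we obtain
$$m_j(y)=\sum_{x\in\bar\Lambda}\partial_yw_j^x-\sum_{x\in\partial\Lambda}\partial_yg_j^x. \tag{20}$$

*Step 2: bounds that may grow with the scale.* Let $i\le j$. By (10), (12) and (15),
$$[g_i^x]_{i,x}\le C4^i/T,\qquad[w_i^x]_{i,x}\le C8^i/T.$$
Let $a_i$ be the maximum of $Te^{|x-y|/\ell_i}\|\partial_yF\|_\infty$ over $F\in\{g_i^x,w_i^x\}$ and over $x,y\in\bar\Lambda$ not both in $\partial\Lambda$. Then $a_0\le C$. For $i<j$, (14) and (15) give $a_{i+1}\le2a_i+C32^i$. Hence for these pairs
$$\|\partial_yg_i^x\|_\infty+\|\partial_yw_i^x\|_\infty\le C32^iT^{-1}e^{-|x-y|/\ell_i}. \tag{21}$$
This proves the first assertion.

Now let $x,y\in\Lambda$. We have $\|w_0^x\|_\infty\le\|\partial_{\mathbf 1}g_0^x\|_\infty\le C/T$, so $\|w_i^x\|_\infty\le C2^i/T$. With $F=w_i^x$, $g=g_i^y$ and $i<j$,
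$$\partial_y^2P_iF=P_i\partial_y^2F-2\operatorname{Cov}(\partial_yF,g)-\operatorname{Cov}(F,\partial_yg)+\operatorname{Cov}\big(F,(g-\langle g\rangle)^2\big).$$
By (15), $\operatorname{Var}g\le C16^i/T$. Using the sup norm bounds just proved, the last three terms are at most $C128^i/T$ in absolute value. Starting from (10), we conclude that
$$\|\partial_y^2w_j^x\|_\infty\le C128^j/T. \tag{22}$$

*Step 3: contraction away from the boundary.* We use the tail bound
$$\sum_{z\in\mathbb Z^2:\ |z|\ge r_j/4}e^{-|z|/\ell_j}\le C\ell_j^2e^{-R^22^j/8}\le p_je^{-Rj}. \tag{23}$$
Suppose $d(x)\ge r_j/2$, and put $n_i=\|w_i^x\|_\infty+[w_i^x]_{i,x}$. If $i<j$ and $d(y)<2\ell_i$, then $|x-y|\ge r_j/4$. So (16), (21) and (23) give
$$n_{i+1}\le10e^{-R/2}n_i+p_je^{-Rj}/T.$$
Since $n_0\le C/T$, we get $\|w_j^x\|_\infty\le p_je^{-Rj/2}/T$.

Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ and (22) now give $\|\partial_yw_j^x\|_\infty\le p_je^{-Rj/4}/T$ for $y\in\Lambda$. The geometric mean of this bound and (21) is
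$$\|\partial_yw_j^x\|_\infty\le p_jT^{-1}e^{-Rj/8}e^{-|x-y|/(2\ell_j)}. \tag{24}$$

*Step 4: summation.* Let $y\in\Omega_j$ in (20). Use (24) when $d(x)\ge r_j/2$. All other terms have $|x-y|\ge r_j/2$ and are covered by (21) and (23). Since $j\ge1$,
$$T|m_j(y)|\le p_je^{-Rj/8}\le(R^Ce^{-R/16})^{j+1}\le\theta_j$$
for $R$ large. ∎

### 4.5 Proof of Proposition 6

Put
$$\varepsilon_j=\frac{2^{-j}}{100},\qquad\kappa_j=\frac1{100}+2\sum_{i<j}\varepsilon_i\le\frac1{20},\qquad G_j=TA^{-1}+2\gamma\sum_{i<j}S_iS_i^{\mathsf T}.$$
For small $\eta$, Lemma 4(i) gives $G_j\le\frac43TA^{-1}$. We prove by induction that
$$(1-\kappa_j)G_j^{-1}\le N_j\le(K+\kappa_j)A/T,\qquad s_j\le C_*/T. \tag{25}$$
The constant $C_*=C_*(K,R)$ is fixed below, and $\eta$ is then chosen so that $\eta C_*\le\frac12$. Thus (25) implies $\gamma s_j\le\frac12$. Together with Lemma 9, it implies the proposition.

*Initial step.* Let $Z=X_0-A_\varphi$. Then
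$$N_0-A_\varphi=\big(Z-\operatorname{diag}(Z\mathbf 1)\big)+\operatorname{diag}\big(1_{\Lambda\setminus\Omega_0}Z\mathbf 1\big).$$
By (9) and Lemma 4(ii)–(iii),
$$\pm(N_0-A_\varphi)\le CR^6\eta A/T\le A/(100T).$$
Also $s_0\le C/T$ by (10).

Now assume (25) up to index $j$. Lemma 9 applies at both $j$ and $j+1$. Write $S=S_j$ and $\ell=\ell_j$. With $\mathcal A$ fixed as in (17), define for a symmetric matrix-valued function $Y$
$$(f,\mathcal R(Y)f')=\langle(f,Yf')\rangle-\gamma\langle S^{\mathsf T}Yf\cdot\mathcal A^{-1}S^{\mathsf T}Yf'\rangle.$$
By (14) and (17), $X_{j+1}=\mathcal R(X_j)$.

*The main term.* Since $\mathcal A>0$,
$$\mathcal R(N_j)\le\langle N_j\rangle\le(K+\kappa_j)A/T. \tag{26}$$
We have $\gamma\|S^{\mathsf T}M_jS\|\le\eta\theta_j4^j\le\frac12$. Hence $\mathcal A\ge\frac12I+\gamma S^{\mathsf T}N_jS$. The right side is a positive multiplication operator, and inversion reverses the inequality. Completing the square gives
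$$\begin{aligned}(f,\mathcal R(N_j)f)&\ge\Big\langle\min_a\Big[(f+Sa,N_j(f+Sa))+\frac{\|a\|^2}{2\gamma}\Big]\Big\rangle\\&\ge(1-\kappa_j)\min_a\Big[(f+Sa,G_j^{-1}(f+Sa))+\frac{\|a\|^2}{2\gamma}\Big]\\&=(1-\kappa_j)(f,G_{j+1}^{-1}f).\end{aligned} \tag{27}$$

*The error.* Let $Z=\mathcal R(X_j)-\mathcal R(N_j)$. Lemma 9 gives
$$|(S^{\mathsf T}N_j\delta_x)_b|\le p_jT^{-1}e^{-|b-x|/\ell}.$$
The same bound holds for $M_j$ with an extra factor $\theta_j$. Every term of $Z$ contains $M_j$, so (18) gives
$$|Z(x,y)|\le p_j\theta_jT^{-1}e^{-|x-y|/(2\ell)}. \tag{28}$$
Write
$$N_{j+1}-\mathcal R(N_j)=\big(Z-\operatorname{diag}(Z\mathbf 1)\big)+\operatorname{diag}(q),\qquad q=Z\mathbf 1-m_{j+1}1_{\Omega_{j+1}}.$$
We claim that
$$|q(y)|\le p_j\theta_jT^{-1}e^{-d(y)/r_{j+1}}. \tag{29}$$
Outside $\Omega_{j+1}$ this follows from (28). On $\Omega_{j+1}$ we have $q=-\mathcal R(N_j)\mathbf 1$. The vector $N_j\mathbf 1=m_j1_{\Lambda\setminus\Omega_j}$ has entries at most $p_j/T$ in absolute value, and it is supported where $d<r_{j+1}/4$. For $y\in\Omega_{j+1}$, (18) therefore gives
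$$|q(y)|\le p_jT^{-1}\sum_{x:\ |x-y|\ge3d(y)/4}e^{-|x-y|/(2\ell)}\le p_jT^{-1}e^{-d(y)/(4\ell)}.$$
This implies (29), because $e^{-r_{j+1}/(8\ell)}\le\theta_j$ and $8\ell\le r_{j+1}$.

By (28), (29) and Lemma 4(ii)–(iii), for $R$ large,
$$\pm\big(N_{j+1}-\mathcal R(N_j)\big)\le p_j\theta_jA/T\le\varepsilon_jA/T\le2\varepsilon_jG_{j+1}^{-1}.$$
With (26) and (27), this proves the form bounds in (25) at index $j+1$.

*The bound on $s_{j+1}$.* Fix $a\in B_{j+1}$ and let $F=\partial_{u_{j+1,a}}V_{j+1}$. By (3), (14) and (15), $[F]_{j,a}\le8e\,s_j$. The form bounds just proved, Lemma 4(i) and $\|M_{j+1}\|\le\theta_{j+1}/T$ give
$$|\partial_{u_{j,b}}F|=|(u_{j,b},X_{j+1}u_{j+1,a})|\le C/T.$$
Hence (13) yields
$$s_{j+1}\le44e^{-R/2}s_j+C_R/T\le\tfrac12s_j+C_R/T.$$
This $C_R$ does not depend on $C_*$. Choosing $C_*\ge2C_R$, large enough also for the initial step, closes the induction. ∎

## 5. Proofs of the main results

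We use two standard bounds for a smooth, strongly log-concave density proportional to $e^{-V}$. The Brascamp–Lieb inequality [7] states that $\operatorname{Var}F\le E(\nabla F,(\operatorname{Hess}V)^{-1}\nabla F)$. The Cramér–Rao inequality states that the covariance matrix is at least $(E\operatorname{Hess}V)^{-1}$.

### Proof of Theorem 3

Choose $n$ with $\Omega_n=\emptyset$, so that $X_n=N_n$. Proposition 6 and the two inequalities give
$$\frac T{2K}A^{-1}\le\operatorname{Cov}_\mu(\sigma)+\Gamma_n\le2TA^{-1}.$$
By Lemma 4(i), $0\le\Gamma_n\le C\eta TA^{-1}\le TA^{-1}/(4K)$. This proves the covariance bounds.

We have $(f,\sigma)=\sum_e\nabla_e(A^{-1}f)\nabla_e\sigma+\text{const}$. Tilting $\mu$ by $e^{s(f,\sigma)}$ therefore adds linear functions to the potentials and preserves (1). So the covariance bounds control the second derivative of $\log\mu(e^{s(f,\sigma)})$ for every $s$. Integrate twice. ∎

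### Covariance with an added mass

For $t>0$ and $y\in\mathbb R^\Lambda$, let $\mu_{t,y}(\sigma)\propto\mu(\sigma)e^{-t\|\sigma-y\|^2/2}$.

**Lemma 10.** For $0<t\le1/\gamma$ and every $y$,
$$\|\operatorname{Cov}_{\mu_{t,y}}(\sigma)\|\le v(t):=\Big(t+\frac\lambda{2T}-\frac{\gamma t^2}2\Big)^{-1}.$$

The coefficient of $t$ is exactly one. This is what gives the sharp exponent in Theorem 1.

*Proof.* Choose $n\ge0$ with $\gamma4^n\le1/t<\gamma4^{n+1}$. Since $\|\Gamma_n\|\le\gamma4^n$, the matrix $\Sigma=t^{-1}I-\Gamma_n$ lies between $0$ and $t^{-1}I$. Also $\theta_n\le16^{-n-1}\le(\gamma t)^2$. Proposition 6 gives
$$X_n\ge\beta I,\qquad\beta:=\frac\lambda{2T}-\frac{\gamma t^2}2\ge-\frac t2.$$
Keeping the boundary values equal to $\tau$, we have
$$W(y):=-\log\mu\big(e^{-t\|\sigma-y\|^2/2}\big)=-\log\mathbb E\,e^{-V_n(y+\Sigma^{1/2}\xi)}+\text{const},$$
where $\xi$ is standard Gaussian in $\mathbb R^\Lambda$. The tilted law of $\xi$ is strongly log-concave, since $I+\beta\Sigma\ge\frac12I$. Differentiate twice, apply Brascamp–Lieb and complete the square:
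$$(f,\operatorname{Hess}W\,f)\ge\min_a\big[\beta\|f+\Sigma^{1/2}a\|^2+\|a\|^2\big]=(f,\beta(I+\beta\Sigma)^{-1}f)\ge\frac{\beta t}{t+\beta}\|f\|^2.$$
The last inequality holds for either sign of $\beta$. Since $\operatorname{Hess}W=tI-t^2\operatorname{Cov}_{\mu_{t,y}}(\sigma)$, the covariance is at most $(t+\beta)^{-1}I$. ∎

### Proof of Theorem 1

(a) We use stochastic localisation as in Chen and Eldan [10]; compare also [3]. Let $\sigma\sim\mu$ and $Y_t=t\sigma+\mathsf B_t$, with $\mathsf B$ an independent Brownian motion in $\mathbb R^\Lambda$. The law of $\sigma$ given $(Y_s)_{s\le t}$ is $\mu_t=\mu_{t,Y_t/t}$. For bounded $F$, the filtering equation reads
$$d\mu_t(F)=\operatorname{Cov}_{\mu_t}(F,\sigma)\cdot d\tilde{\mathsf B}_t,$$
where $\tilde{\mathsf B}$ is a Brownian motion. By approximation we may assume $\inf F>0$. Itô's formula gives
$$-\frac d{dt}\mathbb E\operatorname{Ent}_{\mu_t}F=\frac12\mathbb E\frac{\|\operatorname{Cov}_{\mu_t}(F,\sigma)\|^2}{\mu_tF}.$$

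Lemma 10 covers every linear tilt of $\mu_t$. Hence $\log\mu_t(e^{(f,\sigma-\mu_t\sigma)})\le v(t)\|f\|^2/2$ for all $f$. The entropy variational principle, optimised over $f$, then gives
$$\|\operatorname{Cov}_{\mu_t}(F,\sigma)\|^2\le2v(t)\,\mu_t(F)\operatorname{Ent}_{\mu_t}F.$$
With $a=\eta\lambda/2$,
$$\int_0^{1/\gamma}v(t)\,dt=\int_0^1\frac{ds}{s+a-s^2/2}\le\int_0^1\Big(\frac1{s+a}+1\Big)ds=1+\log(1+1/a).$$
By Grönwall's inequality,
$$\operatorname{Ent}_\mu F\le e(1+1/a)\,\mathbb E\operatorname{Ent}_{\mu_{1/\gamma}}F.$$

The measure $\mu_{1/\gamma}$ has the form (5). By (6) and Jensen's inequality,
$$\mathbb E\operatorname{Ent}_{\mu_{1/\gamma}}F\le2\sum_x\mathbb E\operatorname{Ent}\big(F\mid\sigma_{\Lambda\setminus\{x\}},Y_{1/\gamma}\big)\le2\sum_x\mu(\operatorname{Ent}_xF).$$
Since $\lambda\le4$ and $\eta$ depends only on $K$, this proves (a).

(b) Linearising (a) gives the lower bound. For the upper bound take $F=(f,\sigma)$, where $Af=\lambda f$ and $\|f\|=1$. Theorem 3 gives $\operatorname{Var}_\mu F\ge T/(4K\lambda)$. By (4) with $v=T/4$ and $\kappa=K$, the Dirichlet form $\sum_x\mu(\operatorname{Var}_xF)$ is at most $CT$.

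(c) By (a) and convexity, the operator $|\Lambda|^{-1}\sum_xE_x$ contracts entropy by the factor $1-c\lambda/|\Lambda|$. The semigroup $e^{t\mathcal G}$ is a Poisson mixture of its powers, with mean $t|\Lambda|$. It therefore contracts entropy by $e^{-c\lambda t}$. Apply this to $1_{\{\sigma\}}/\mu(\sigma)$ and use Pinsker's inequality. ∎

### Proof of Corollary 2

Here $\lambda$ is of order $L^{-2}$. Constants in this proof may depend on $U$ and $T$.

Normalise $\min U=0$. Keeping only the edges of a spanning forest rooted in $\partial\Lambda$ bounds the partition function by $(\sum_ne^{-U(n)/T})^{L^2}$. If $\sigma$ and $\tau$ are bounded by $L^k$, it follows that $\log(1/\mu(\sigma))\le CL^{2k+2}$. Theorem 1 now gives the assertions for general $U$.

For the Discrete Gaussian model with $\tau=0$, put
$$\psi(x)=\prod_{i=1,2}\sin\frac{\pi x_i}{L+1},\qquad f=\psi\Big/\sum_x\psi(x),\qquad\sigma_0=\lfloor L^3\psi\rfloor.$$
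Then $0\le f\le CL^{-2}$, $(f,\sigma_0)\ge cL^3$ and $(\sigma_0,A\sigma_0)\le CL^6$. By (4), an updated height differs from the average of its neighbours by $O(1)$ in mean square. Hence
$$\mathcal G(f,\sigma)=-\tfrac\lambda4(f,\sigma)+O(1),\qquad\mathcal G(\sigma,A\sigma)\le-\tfrac14\|A\sigma\|^2+CL^2.$$
For $t\le L^4$, the second bound gives $\mathbb E\int_0^t\|A\sigma_s\|^2ds\le CL^6$. The martingale part of $(f,\sigma_t)$ therefore has expected quadratic variation at most
$$CL^{-4}\,\mathbb E\int_0^t\big(\|A\sigma_s\|^2+L^2\big)ds\le CL^2.$$
By variation of constants, $(f,\sigma_t)-e^{-\lambda t/4}(f,\sigma_0)$ has root mean square $O(L^2)$. At $t=2\lambda^{-1}\log L$ we thus have $(f,\sigma_t)\ge cL^{5/2}$ with probability tending to one.

Under $\mu$, the variable $(f,\sigma)$ has mean zero by symmetry and bounded variance by Theorem 3. So the total variation distance at this time tends to one. ∎
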